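\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,upgreek}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mrm}{\mathrm}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Plectic Jacobians and the Mumford--Tate conjecture}
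\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Mumford--Tate conjecture, at every prime, for a large class of compact quaternionic Shimura surfaces. In any dimension, provided the relevant Shimura curves exist, we show that the Mumford--Tate group and the $\ell$-adic monodromy group are conjugate, so that the Hodge and Tate conjectures are equivalent for products of such varieties. Both results rest on the determination of Fornea's plectic Jacobians up to isogeny, which we obtain from a relative trace formula for a pair of distinct tori.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Galois action on the cohomology of a quaternionic Shimura variety (QSV) has been understood for decades: every newform contributes a tensor product of two-dimensional representations, one for each real place where the quaternion algebra splits. Much less is known about the Hodge structure. Oda conjectured that it factors in the same way, the factors being the first cohomology groups of the conjugates of an abelian variety (\cite{Oda82}, \cite{Oda83}). Using the plectic formalism of Nekov\'a\v{r} and Scholl (\cite{NS16}), Fornea attached to a QSV one complex abelian variety for each split place, its \emph{plectic Jacobians}, and predicted that they all come from a single abelian variety over the totally real field (\cite{For23}).

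\noindent Behind these predictions lies the Mumford--Tate conjecture, according to which the Hodge structure and the Galois representation of a variety over a number field have the same invariant tensors. For surfaces which are not built from curves or abelian varieties, the available proofs require $h^{2,0}=1$ and a non-trivial variation of Hodge structure (\cite{And96}, \cite{Moo17}). Quaternionic Shimura surfaces are rigid and their geometric genus is unbounded. The difficulty is then to rule out accidental relations between the periods of different newforms. We do so by identifying the plectic Jacobians, which brings Faltings' theorem to bear on the question.

\subsection{Main results}
Let $F$ be a totally real field and let $B/F$ be a quaternion division algebra of discriminant $\mathfrak d$, split at the real places in $\Sigma=\{\nu_1,\dots,\nu_r\}$, $r\ge1$. By a QSV we mean a Shimura variety for $B^\times/F^\times$ of any level, viewed over $\overline\Q\subset\C$. We write $X_B(\mathfrak n)$ for the one given by an Eichler order of level $\mathfrak n$ prime to $\mathfrak d$. Quotient singularities are harmless, since all cohomology groups have coefficients in a field of characteristic zero.

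\begin{definition}
For $X/\overline\Q$, let $\mrm{MT}(X)$ be the Mumford--Tate group of $\mrm H^*(X(\C),\Q)$. Let $G_\ell(X)$ be the identity component of the Zariski closure of the Galois image on $\mrm H^*_{\text{\'et}}(X,\Q_\ell)$, for any model over a number field. The \emph{Mumford--Tate conjecture} asserts that Artin's comparison isomorphism identifies $\mrm{MT}(X)_{\Q_\ell}$ with $G_\ell(X)$.
\end{definition}

\begin{thmx}\label{A}
Suppose that $r=2$, that $\mathfrak d\neq1$, and that one of the following holds:
\begin{enumerate}
\item[(i)] if $a,b\in F$ satisfy $\nu_1(a)=\nu_2(b)$, then $a=b$;
\item[(ii)] an automorphism of $F$ exchanges $\nu_1$ with $\nu_2$ and preserves $\mathfrak d$;
\item[(iii)] there is a prime $\mathfrak q\mid\mathfrak d$ with $F_{\mathfrak q}=\Q_q$ such that no other prime above $q$ divides $\mathfrak{dn}$.
\end{enumerate}
Then the Mumford--Tate conjecture holds for the surface $X_B(\mathfrak n)$ at every prime $\ell$.
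\end{thmx}

\begin{remark}
Condition (i) holds for all $B$ and $\mathfrak n$ if $F$ has degree $d\ge3$ and its Galois closure has group $S_d$. If $F$ is real quadratic and $\mathfrak n$ is prime to the norm of $\mathfrak d$, then (ii) or (iii) holds for every totally indefinite division algebra $B$. Over any $F\ne\Q$, condition (iii) holds for infinitely many $B$.
\end{remark}

\noindent In arbitrary dimension we identify the two groups up to conjugation.

\begin{thmx}\label{B}
Let $X$ be a product of QSVs, possibly attached to different fields. Assume that each factor has $[F:\Q]$ odd or $\mathfrak d\ne1$. Then, for every $\ell$, the groups $\mrm{MT}(X)_{\Q_\ell}$ and $G_\ell(X)$ are conjugate by a graded automorphism of $\mrm H^*_{\text{\rm\'et}}(X,\Q_\ell)$, and in each degree the spaces of Hodge classes and of Tate classes have the same dimension. In particular, the Hodge and Tate conjectures for $X$ are equivalent.
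\end{thmx}

\noindent The hypothesis is automatic for factors of odd dimension. Under condition (iii) we also prove both conjectures for $X_B(\mathfrak n)$, its square and its cube, for any $r$ (Corollary \ref{cubes}).

\subsubsection{The plectic Oda conjecture.}
By a \emph{newform} we mean a cuspidal representation $\pi$ of $\mrm{PGL}_2(\A_F)$ of parallel weight two. Let $L$ be its Hecke field. If $\pi$ transfers to $B$, its multiplicity space $H(\pi,B)$ in the rational cohomology is an $L$-vector space of dimension $2^r$. It carries a plectic Hodge structure and partial complex conjugations $\Fr_\nu$, $\nu\in\Sigma$. Suppose that
\begin{equation}\label{SC}
[F:\Q]\ \text{is odd, or $\pi$ is square-integrable at some finite place.}
\end{equation}
Then Shimura curves provide an abelian variety $A_\pi/F$ with real multiplication by $L$. We write $A_{\pi,\nu}$ for its complex fibre at $\nu$.

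\begin{thmx}\label{C}
If $\pi$ transfers to $B$ and satisfies \eqref{SC}, there is an $L$-linear isomorphism of rational plectic Hodge structures
\[
H(\pi,B)\cong \mrm H^1(A_{\pi,\nu_1},\Q)\otimes_L\cdots\otimes_L\mrm H^1(A_{\pi,\nu_r},\Q)
\]
under which $\Fr_\nu$ corresponds to complex conjugation on $A_{\pi,\nu}$.
\end{thmx}

\noindent For $L=\Q$ this is \cite[Conjecture 5.5]{For23} under hypothesis \eqref{SC}. It also gives \cite[Conjecture 1.6]{For23} up to isogeny when $[F:\Q]$ is odd or $\mathfrak d\ne1$ (Corollary \ref{jac}).

Relations among the periods of Hilbert modular forms up to algebraic factors go back to Shimura, Harris (\cite{Har93}) and Yoshida (\cite{Yos95}). Oda, and Murty and Ramakrishnan, used forms of half-integral weight to compare periods (\cite{Oda82}, \cite{Oda83}, \cite{MR87}). Ichino and Prasanna compared the Hodge structures attached to two quaternion algebras with the same set $\Sigma$ (\cite{IP23}). Closest to Theorem \ref{C} is the work of Guitart and Molina (\cite{GM25}), who derived partial evidence for Oda's conjecture from Waldspurger's formula. That formula computes squares of periods, whereas Theorem \ref{A} needs relations over $L$ itself, with compatible signs at all embeddings of $L$.

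We therefore prove an identity between the periods themselves. Four quadratic characters $\eta_1,\dots,\eta_4$ can be paired off as $(12)(34)$ or as $(13)(24)$. Each pairing gives a product of two toric periods, on algebras of different signatures. We compare the two products by a relative trace formula in the style of Jacquet (\cite{Jac86}). Orbits for two distinct tori are classified as in Gross--Kohnen--Zagier (\cite{GKZ87}) and Howard--Shnidman (\cite{HS19}). The orbital integrals match because they are the coefficients of a single dihedral form, induced from two different fields. Another linear identity between toric periods, for CM forms, appears in \cite{Cha18}.

\begin{remark}
We do not show that the isomorphism of Theorem \ref{C} is Galois equivariant. This is why Theorem \ref{B} only gives conjugacy, why Theorem \ref{A} needs one of the conditions (i)--(iii), and why plectic Jacobians are only determined up to isogeny. We prove nothing when \eqref{SC} fails, in which case even the existence of $A_\pi$ is open.
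\end{remark}

\section{Periods of quaternionic Shimura varieties}

\subsection{Multiplicity spaces}
Put $\A=\A_F$ and $G=B^\times/F^\times$. For a compact open subgroup $U\subset G(\A_f)$ let
\[
X_U(\C)=G(F)\backslash(\C\smallsetminus\R)^\Sigma\times G(\A_f)/U .
\]
The involution $\Fr_\nu$ conjugates the $\nu$-th coordinate. Equivalently, it is right translation by $\mrm{diag}(-1,1)$ at $\nu$. By \cite{MS63} and \cite{JL70}, the cohomology of $X_U$ is the sum of two Hecke-stable pieces. The first is spanned by monomials in the Chern classes of the $r$ tautological line bundles on the connected components. The second, the \emph{cuspidal part}, lies in degree $r$ and equals
\begin{equation}\label{cusp}
\bigoplus_\pi\ \Pi^U\otimes_L H(\pi,B).
\end{equation}
Here $\pi$ runs over the Galois orbits of newforms that transfer to $B$, and $\Pi$ is the model over $L$ of the finite part of the transfer $\pi^B$. The field $L$ is totally real, and we write $\pi^\sigma$ for the conjugate attached to $\sigma\colon L\to\R$.

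For $\epsilon\in\{\pm1\}^\Sigma$, the simultaneous eigenspace of the $\Fr_\nu$ on $H(\pi,B)$ with eigenvalues $\epsilon_\nu$ is a line $Le_\epsilon$. The holomorphic classes form a free $L\otimes\C$-module of rank one, with generator
\[
\omega=\sum_\epsilon\Omega^\epsilon e_\epsilon .
\]
The $2^r$ summands of the plectic Hodge decomposition are generated by the translates of $\omega$ under products of the $\Fr_\nu$. In particular $\Omega^\epsilon=(\Omega^\epsilon_\sigma)_\sigma$ lies in $(L\otimes\C)^\times$.

\begin{definition}
For $\nu\in\Sigma$, let $\epsilon'$ be obtained from $\epsilon$ by changing the sign at $\nu$. We set
\[
\tau_\nu(\pi,B,\epsilon):=\Omega^\epsilon/\Omega^{\epsilon'}\ \in\ (L\otimes\C)^\times/L^\times .
\]
\end{definition}

\subsection{Shimura curves}
Assume \eqref{SC}. For every real place $\nu$ there is a quaternion algebra $C$, split at $\nu$ and at no other real place, to which $\pi$ transfers. The Jacobians of its Shimura curves have a factor $A_\pi/F$ with the same $L$-valued Frobenius traces as $\pi$ (\cite{Car86}, \cite[Ch.~3]{YZZ13}). By \cite{Fal83}, its $L$-linear isogeny class depends neither on $C$ nor on $\nu$. Complex conjugation on the canonical model is $\Fr_\nu$ (\cite{Shi75}). Hence $H(\pi,C)\cong\mrm H^1(A_{\pi,\nu},\Q)$, compatibly with Hodge structures and involutions, and
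\begin{equation}\label{indep}
\tau_\nu(A_\pi,\epsilon_\nu):=\tau_\nu(\pi,C,\epsilon_\nu)\quad\text{does not depend on }C.
\end{equation}

\begin{lemma}\label{reduction}
Theorem \ref{C} holds if $\tau_\nu(\pi,B,\epsilon)=\tau_\nu(A_\pi,\epsilon_\nu)$ for all $\nu$ and $\epsilon$.
\end{lemma}
\begin{proof}
Let $\Omega_\nu^+e_{\nu,+}+\Omega_\nu^-e_{\nu,-}$ generate the holomorphic classes of $A_{\pi,\nu}$. By assumption, the class of $\Omega^\epsilon/\prod_\nu\Omega_\nu^{\epsilon_\nu}$ modulo $L^\times$ is unaffected by changing any one sign. After rescaling the $e_\epsilon$, the quotient itself is independent of $\epsilon$. The map $e_\epsilon\mapsto\otimes_\nu e_{\nu,\epsilon_\nu}$ then respects the involutions and the holomorphic classes, hence the whole plectic Hodge decomposition.
\end{proof}

\section{Orbital integrals for a pair of tori}\label{orbital}

Fix quadratic Hecke characters $\eta_1,\dots,\eta_4$ of $F$, linearly independent over $\mathbb F_2$. Let $K_{ij}$ be the quadratic field cut out by $\eta_i\eta_j$, and let $M$ be the one cut out by $\eta_1\eta_2\eta_3\eta_4$. The biquadratic fields
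\[
E=K_{12}\otimes_FK_{34},\qquad E'=K_{13}\otimes_FK_{24}
\]
are both quadratic over $M$, with characters $\eta_{E/M}=\eta_1\eta_2\circ\N_{M/F}$ and $\eta_{E'/M}=\eta_1\eta_3\circ\N_{M/F}$. Exchanging the indices $2$ and $3$ turns every construction below into another one, which we mark with a prime.

\subsection{Orbits}
Let $k$ be $F$ or a completion of $F$, and let a subscript $k$ denote base change. Set
\[
\Xi(k)=\{\xi\in M_k^\times:\ \Tr_{M/F}\xi=1\}.
\]
Let $D/k$ be a quaternion algebra with embeddings of $K_{12,k}$ and $K_{34,k}$. The rule $(a\otimes b)x=axb$ makes $D$ a free $E_k$-module of rank one, as one checks over $\bar k$. The adjoint of $a\otimes b$ for the norm form is $\bar a\otimes\bar b$. Hence there is a unique quadratic form $Q\colon D\to M_k$ with
\[
Q(ex)=\N_{E/M}(e)Q(x),\qquad \Tr_{M/F}Q(x)=\Nrd(x).
\]
We call $\gamma\in D^\times$ \emph{regular} if $Q(\gamma)$ is invertible. In that case we call
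\[
\xi(\gamma):=Q(\gamma)/\Nrd(\gamma)\in\Xi(k)
\]
an \emph{invariant} of $D$.

\begin{lemma}\label{orbits}
The map $\xi$ is injective on the regular double cosets in $K_{12,k}^\times\backslash D^\times/K_{34,k}^\times$. Every $\xi\in\Xi(k)$ is an invariant of exactly one quaternion algebra $D_\xi$, whose formation commutes with base change. Moreover, $D_{\xi_1}\cong D_{\xi_2}$ if and only if $\xi_1/\xi_2\in k^\times\N_{E/M}(E_k^\times)$.
\end{lemma}
\begin{proof}
If $\xi(e\gamma)=\xi(\gamma)$, then $\N_{E/M}(e)\in k^\times$. This condition defines the torus $(K_{12}^\times\times K_{34}^\times)/\mathbb G_m$, so $e=a\otimes b$ by Hilbert's Theorem 90. This proves injectivity.

Write $K_{12}=F(\sqrt{d_1})$, $K_{34}=F(\sqrt{d_2})$ and $\xi=\frac12(1+t/\sqrt{d_1d_2})$, so that $t^2\ne d_1d_2$. The relations
\[
u_1^2=d_1,\qquad u_2^2=d_2,\qquad u_1u_2+u_2u_1=2t
\]
define a quaternion algebra $D_\xi$ in which $\xi(1)=\xi$. Conversely, if $\xi(\gamma)=\xi$ in $D$, then $\sqrt{d_1}$ and $\gamma\sqrt{d_2}\gamma^{-1}$ satisfy these relations, so $D\cong D_\xi$. By Skolem--Noether, the set of invariants of $D$ does not depend on the embeddings. Since the invertible values of $Q$ form one coset of $\N_{E/M}(E_k^\times)$, this set is the intersection of $\Xi(k)$ with one coset of $k^\times\N_{E/M}(E_k^\times)$.
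\end{proof}

\subsection{A doubly dihedral representation}

\begin{lemma}\label{dihedral}
There are unitary Hecke characters $\psi$ of $E$ and $\psi'$ of $E'$ with the following properties.
\begin{enumerate}
\item[(a)] The restriction of $\psi$ to $K_{ij}$ is $\eta_i\circ\N_{K_{ij}/F}$ for $ij=12,34$. The same holds for $\psi'$ and $ij=13,24$.
\item[(b)] They induce the same representation $\rho$ of the Weil group of $M$.
\item[(c)] There is a Hecke character $\theta$ of $M$, trivial on $\A^\times$, with $\psi^2=\theta\circ\N_{E/M}$ and $\psi'^2=\theta\circ\N_{E'/M}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The formula $a\otimes b\mapsto\eta_1(\N a)\eta_3(\N b)$ defines an automorphic character of the subtorus $(K_{12}^\times\times K_{34}^\times)/\mathbb G_m$ of $E^\times$. Let $\psi$ be any unitary extension of it. For the conjugation $c$ of $E/M$ one has
\[
e/e^c=\N_{E/K_{12}}(e)\,\N_{E/K_{34}}(e)\,\N_{E/F}(e)^{-1},
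\]
and therefore
\begin{equation}\label{psic}
\psi/\psi^c=\eta_1\eta_3\circ\N_{E/F}=\eta_{E'/M}\circ\N_{E/M}\neq1 .
\end{equation}
Thus $\rho=\Ind_E^M\psi$ is irreducible and $\rho\otimes\eta_{E'/M}\cong\rho$. It follows that $\rho=\Ind_{E'}^M\psi'$ for some $\psi'$.

The tensor induction of $\rho$ from $M$ to $F$ is
\[
\Ind_{K_{12}}^F(\psi|_{K_{12}})\oplus\Ind_{K_{34}}^F(\psi|_{K_{34}})=\eta_1\oplus\eta_2\oplus\eta_3\oplus\eta_4 .
\]
Computing it from $\psi'$ instead, we see that $\Ind_{K_{13}}^F(\psi'|_{K_{13}})$ is a sum of two of the $\eta_i$ whose ratio is $\eta_1\eta_3$. By linear independence it is $\eta_1\oplus\eta_3$. The same argument applies to $K_{24}$, which proves (a).

Finally, put $\theta=\det\rho\cdot\eta_{E/M}\,\eta_{E'/M}=\psi|_M\cdot\eta_{E'/M}$. It is trivial on $\A^\times$ and symmetric in $E$ and $E'$. So (c) follows from \eqref{psic} and its primed version.
\end{proof}

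\subsection{Transfer at finite places}
Let $B/F$ contain $K_{12}$ and $K_{34}$, and let $T,\wt T\subset G$ be the corresponding tori. We identify $B$ with $E$ through $e\mapsto e\cdot1$, so that $\psi_v(\gamma)$ makes sense for regular $\gamma\in B_v^\times$. At finite places we use Haar measures giving rational volume to compact open subgroups, and volume one to the standard maximal compact subgroups whenever the group is unramified. For $\Phi\in C_c^\infty(G(F_v))$ and regular $\gamma$, set
\[
I(\gamma,\Phi)=\int_{T(F_v)\times\wt T(F_v)}\Phi(t\gamma\tilde t\,)\,\eta_1(\N t)\,\eta_3(\N\tilde t\,)\,dt\,d\tilde t,\qquad O(\xi(\gamma),\Phi)=\psi_v(\gamma)\,I(\gamma,\Phi).
\]
The function $O$ is well defined by Lemmas \ref{orbits} and \ref{dihedral}(a). We extend it by zero to $\Xi(F_v)$. Now let $B'/F$ contain $K_{13}$ and $K_{24}$.

\begin{definition}
A function $\Phi'\in C_c^\infty(G'(F_v))$ is a \emph{transfer} of $\Phi$ if $O'(\xi,\Phi')=O(\xi,\Phi)$ for every invariant $\xi$ of $B'_v$. A finite place $v\nmid2$ is \emph{good} for $B$ if $E$, $E'$, $\psi$, $\psi'$ are unramified above $v$, the element $Q(1)$ is a unit at $v$, and $\mathcal O_{E_v}\cdot1$ is a maximal order of $B_v\cong\mrm M_2(F_v)$.
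\end{definition}

\noindent All but finitely many places are good.

\begin{proposition}\label{transfer}
Let $v$ be a finite place.
\begin{enumerate}
\item[(a)] Every $\Phi\in C_c^\infty(G(F_v))$ has a transfer.
\item[(b)] Let $v$ be good for $B$ and let $h$ lie in the spherical Hecke algebra. If $O(\xi,h)\ne0$, then $D'_\xi$ is split. If $v$ is also good for $B'$, then $h$ is a transfer of $h$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) For a Schwartz function $\varphi$ on $B_v$ and $m\in M_v^\times$, put
\[
W_\varphi(m)=\int_{Q(x)=m}\varphi(x)\psi_v(x)\,dx,
\]
using a Haar measure on the kernel of $\N_{E/M}$. Write $\Phi$ as the pushforward of some $\varphi\in C_c^\infty(B_v^\times)$. The double coset with invariant $\xi$ is $\{x: Q(x)\in F_v^\times\xi\}$. So, for a suitable normalization of the measure,
\begin{equation}\label{OW}
O(\xi,\Phi)=\int_{F_v^\times}W_\varphi(n\xi)\,d^\times n\qquad\forall\ \xi\in\Xi(F_v).
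\end{equation}

As $\varphi$ ranges over all Schwartz functions, the $M_v^\times$-translates of the functions $|m|^{1/2}W_\varphi(m)$ span the Kirillov model of the representation of $\mrm{GL}_2(M_v)$ attached to $\Ind\psi_v$. This is the construction of that representation from the Weil representation (\cite[\S3]{JL70} for split factors, \cite[Theorems 4.6, 4.7]{JL70} for the others). By Lemma \ref{dihedral}(b), the primed construction spans the same space. Therefore our $W_\varphi$ is a finite sum
\[
W_\varphi(m)=\sum_jW'_{\varphi'_j}(m_jm),\qquad m_j\in M_v^\times .
\]
If $m_j\notin F_v^\times\N_{E'/M}(E_v'^\times)$, the $j$-th term vanishes on $F_v^\times\xi$ for every invariant $\xi$ of $B_v'$, and we discard it. In the other terms we may assume $m_j\in F_v^\times$ after translating and rescaling $\varphi_j'$.

Let $Y\subset F_v^\times$ be a compact open set containing $\Nrd(\operatorname{supp}\varphi)$. Then $W_\varphi(m)=0$ unless $\Tr m\in Y$. So we may multiply $\varphi'_j$ by the characteristic function of $\{\Nrd\in m_jY\}$, which makes it compactly supported in $B_v'^\times$. By \eqref{OW}, the pushforward of $\sum_j\varphi_j'$ is a transfer of $\Phi$.

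(b) For $n\ge0$, let $h_n$ be the pushforward of the characteristic function of
\[
\{x\in\mathcal O_{E_v}\cdot1:\ \mrm{ord}_v\Nrd(x)=n\}.
\]
These functions span the spherical Hecke algebra. The norm of $E_v/M_v$ is surjective on units. Hence, for a uniformizer $\varpi$ and every $\xi\in\Xi(F_v)$,
\[
O(\xi,h_n)=\sum_{\mathfrak a\subset\mathcal O_{E_v},\ \N_{E/M}\mathfrak a=(\varpi^n\xi)}\psi_v(\mathfrak a).
\]
This is the coefficient of $L(s,\rho)$ at the ideal $(\varpi^n\xi)$, so it equals the analogous sum for $E'$ and $\psi'$. The last assertion follows. If the sum is non-zero, then $\varpi^n\xi$ is a norm from $E'_v$, and $D'_\xi\cong D'_{1/2}$ by Lemma \ref{orbits}. The latter algebra is generated by two anticommuting square roots of units. It is split because $v\nmid2$.
\end{proof}

\noindent The next lemma keeps track of fields of definition.

\begin{lemma}\label{signs}
Suppose that $B$ and $B'$ have a common invariant in $\Xi(F)$. There are constants $\delta_v\in\C^\times$, almost all equal to $1$ and with $\prod_v\delta_v=1$, such that
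\[
\psi_v(\gamma)/\psi'_v(\gamma')=\pm\delta_v\qquad\text{whenever}\quad\xi(\gamma)=\xi'(\gamma').
\]
If $v$ is finite and $\Phi$ is $\Q$-valued, then $\Phi$ has a transfer with values in $\delta_v\Q$.
\end{lemma}
\begin{proof}
By Lemma \ref{dihedral}(c) we have $\psi_v(\gamma)^2=\theta_v(\xi(\gamma)/\xi(1))$, and likewise for $\gamma'$. So the square of the ratio is the constant $\theta_v(\xi'(1)/\xi(1))$. We take $\delta_v=\psi_v(\gamma_0)/\psi'_v(\gamma'_0)$, where $\gamma_0\in B^\times$ and $\gamma_0'\in B'^\times$ have the same invariant.

The conditions for $\delta_v\Phi'$ to be a transfer read $I'(\gamma',\Phi')=\pm I(\gamma,\Phi)$ or $I'(\gamma',\Phi')=0$. They are linear equations with rational coefficients in the values of $\Phi'$. A complex solution exists by Proposition \ref{transfer}. Composing it with a $\Q$-linear projection $\C\to\Q$ gives a rational one.
\end{proof}

\section{The relative trace formula}

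We keep the notation of Section \ref{orbital}. We assume that $B$ is a division algebra and that $K_{12}$, $K_{34}$ are real at all places of $\Sigma$. They are necessarily complex at the other real places. Let $\epsilon,\tilde\epsilon\in\{\pm1\}^\Sigma$ be the signs of $\eta_1$ and $\eta_3$.

\subsection{Archimedean characters}
Let $v$ be a real place. After translating test functions on the left and on the right, we may assume that $T(F_v)=\wt T(F_v)$ is the standard torus. Then $\xi=(x,1-x)$, and we normalize measures as follows.
\begin{itemize}
\item[$\bullet$] If $v\notin\Sigma$, then $x=|a|^2$ for a unit quaternion $a+bj$. We use probability measures.
\item[$\bullet$] If $v\in\Sigma$, then $x=ad/(ad-bc)$. On each connected component we use hyperbolic arc length for the torus, and hyperbolic area times the probability measure on rotations for the group.
\end{itemize}

We realize the discrete series of weight two on the square-integrable harmonic $1$-forms of the upper half plane, with inner product $\int\beta_1\wedge*\bar\beta_2$. The functionals
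\[
\ell_+(\beta)=\int_0^{i\infty}\beta,\qquad\ell_-(\beta)=\int_0^{i\infty}*\beta
\]
transform under the diagonal torus by the trivial and the sign character. They are the only such functionals up to scalars (\cite{Wal85}). The vectors of weight $\pm2$ are $dw$ and $d\bar w$ in the disc model. Hence the vector $\alpha$ of weight two with $\ell_+(\alpha)=2$ satisfies $\ell_-(\alpha)=\pm2i$ and $\|\alpha\|^2=2\uppi$.

\begin{definition}
For $\Phi\in C_c^\infty(G(F_v))$, set $j_v(\Phi)=\int\Phi$ if $v\notin\Sigma$. If $v\in\Sigma$, set
\[
j_v(\Phi)=\frac{i\,\|\alpha\|^2}{\ell_{\epsilon_v}(\alpha)\overline{\ell_{\tilde\epsilon_v}(\alpha)}}\ \sum_\beta\ell_{\epsilon_v}(\Phi\cdot\beta)\,\overline{\ell_{\tilde\epsilon_v}(\beta)},
\]
where $\beta$ runs over an orthonormal basis of weight vectors.
\end{definition}

\begin{lemma}\label{arch}
Let $x\mapsto\gamma_x$ be a continuous choice of elements with invariant $(x,1-x)$, for $0<x<1$. There is $c\in\Q^\times$ such that, for all $\Phi$ supported in $\{0<x<1\}$,
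\[
j_v(\Phi)=\begin{cases}
\displaystyle c\int_0^1I(\gamma_x,\Phi)\,dx&\text{if }v\notin\Sigma\text{ or }\epsilon_v=-\tilde\epsilon_v,\\[3mm]
\displaystyle\frac{ic}{\uppi}\int_0^1I(\gamma_x,\Phi)\log\frac{x}{1-x}\,dx&\text{if }v\in\Sigma\text{ and }\epsilon_v=\tilde\epsilon_v.
\end{cases}
\]
\end{lemma}
\begin{proof}
For $v\notin\Sigma$, the claim says that $|a|^2$ is uniformly distributed on the $3$-sphere.

Let $v\in\Sigma$. Averaging over the rays from $0$ shows that $\ell_+$ and $\ell_-$ are represented, up to sign, by the forms $\uppi^{-1}d\log|z|$ and $\uppi^{-1}d\arg z$. So the sum over $\beta$ equals $\int\Phi(g)\kappa(g)\,dg$, where $\pm\kappa(g)$ is an integral along the translate of the imaginary axis by $g^{-1}$. The integrand is the first form if $\epsilon_v=\tilde\epsilon_v$, and the second form otherwise. The condition $0<x<1$ means that the two geodesics cross. Thus
\[
\kappa(\gamma_x)=\pm\uppi^{-1}\log\tfrac{x}{1-x},\qquad\text{respectively}\qquad\kappa(\gamma_x)=\pm1,
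\]
with a sign independent of $x$.

Let $s,\tilde s$ be the positions of the crossing point on the two geodesics and $\vartheta$ the angle. Then $x=\cos^2(\vartheta/2)$, and the kinematic formula gives
\[
dg=(2\uppi)^{-1}\sin\vartheta\,d\vartheta\,ds\,d\tilde s=\uppi^{-1}dx\,ds\,d\tilde s .
\]
The factor in front of the sum in the definition of $j_v$ is $i\uppi/2$ if $\epsilon_v=\tilde\epsilon_v$, and $\pm\uppi/2$ otherwise. Multiplying the three contributions gives the claim.
\end{proof}

\subsection{The spectral side}
Write $[T]=T(F)\backslash T(\A)$, and consider the periods
\[
P(f)=\int_{[T]}f(t)\,\eta_1(\N t)\,dt,\qquad\wt P(f)=\int_{[\wt T]}f(t)\,\eta_3(\N t)\,dt .
\]
All quotients involved are compact. Since $E$ is a field, every $\gamma\in G(F)$ is regular, and its stabilizer in $T\times\wt T$ is trivial. Integrating the kernel of $\Phi=\otimes_v\Phi_v$ over $[T]\times[\wt T]$ therefore gives
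\begin{equation}\label{RTF}
\sum_{\xi\in\Xi(F)}\prod_vO(\xi,\Phi_v)=\sum_\varrho J_\varrho(\Phi),\qquad J_\varrho(\Phi)=\sum_fP(\Phi\cdot f)\overline{\wt P(f)} .
\end{equation}
Here $\varrho$ runs over the automorphic representations of $G(\A)$ and $f$ over an orthonormal basis of $\varrho$. The sums converge absolutely. On the left we used that $\psi$ is trivial on $E^\times$. We also used that $\xi$ is an invariant of $B$ as soon as it is one of every $B_v$, by Lemma \ref{orbits}. We abbreviate $J_{\pi^B}$ to $J_\pi$.

\begin{proposition}\label{spectral}
Let $\pi$ be a newform that transfers to $B$, and suppose that the finite part $\Phi_f$ is $\Q$-valued. There is $a=a(\Phi_f)\in L$ such that
\[
J_{\pi^\sigma}(\Phi)=\sigma(a)\cdot\frac{\Omega_\sigma^{\epsilon}}{\Omega_\sigma^{-\tilde\epsilon}}\cdot\prod_{v\mid\infty}j_v(\Phi_v)\qquad\forall\ \sigma\colon L\to\R .
\]
If $P$ and $\wt P$ are both non-zero on $\pi^B$, then $a\ne0$ for some factorizable $\Phi_f$.
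\end{proposition}
\begin{proof}
For $\phi\in\Pi$, consider the holomorphic $r$-form with class $\phi\otimes\omega_\sigma$. Evaluating it on the translates of the vertical unit tangent vectors at $(i,\dots,i)$ gives an automorphic form $f_\phi$. We identify the transfer of $\pi^\sigma$ with a tensor product in such a way that $f_\phi=\phi\otimes\alpha^{\otimes\Sigma}$.

Let $g\in G(F\otimes\R)$ conjugate the standard torus to $T$. With our measures, $P(g\cdot f_\phi)$ is the integral of the holomorphic form over a rational combination of real $r$-tori, each a quotient of a product of geodesics. This cycle does not depend on $\sigma$, and $\Fr_\nu$ multiplies it by $\epsilon_\nu$. The same applies to $\wt P$. So there are $L$-linear forms $\lambda,\tilde\lambda\colon\Pi\to L$ with
\begin{equation}\label{toric}
P(g\cdot f_\phi)=\sigma(\lambda(\phi))\,\Omega_\sigma^\epsilon,\qquad\wt P(\tilde g\cdot f_\phi)=\sigma(\tilde\lambda(\phi))\,\Omega_\sigma^{\tilde\epsilon}.
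\end{equation}

The Petersson product $(f_\phi,f_{\phi'})$ is a rational multiple of $i^r$ times the cup product of $\phi\otimes\omega_\sigma$ with $\phi'\otimes\bar\omega_\sigma$. The class $\omega$ pairs trivially with all the non-trivial $\Fr$-translates of $\bar\omega$. So we may replace $\bar\omega$ by $2^r$ times its $\tilde\epsilon$-component. Each $\Fr_\nu$ reverses the orientation, so $e_{\tilde\epsilon}$ pairs only with $e_{-\tilde\epsilon}$. Thus
\begin{equation}\label{pet}
(f_\phi,f_{\phi'})=i^{-r}\,\sigma(b(\phi,\phi'))\,\Omega_\sigma^{-\tilde\epsilon}\,\overline{\Omega_\sigma^{\tilde\epsilon}}
\end{equation}
for a non-degenerate invariant $L$-bilinear form $b$ on $\Pi$.

By uniqueness of the local functionals, \eqref{toric} determines $P$ and $\wt P$ on the whole representation, and \eqref{pet} determines its inner product. Let $\Phi_f$ be bi-invariant under $U$, and let $\{\phi_k\}$, $\{\phi_k^\vee\}$ be bases of $\Pi^U$ dual under $b$. Substituting in the definition of $J_{\pi^\sigma}$ gives the formula, with
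\[
a=\sum_k\lambda(\Phi_f\cdot\phi_k)\,\tilde\lambda(\phi_k^\vee).
\]
If $P$ and $\wt P$ are non-zero, then so are $\lambda$ and $\tilde\lambda$ on $\Pi^U$ for small factorizable $U$. The characteristic functions of double cosets span $\mrm{End}_L(\Pi^U)$ over $L$, so one of them gives $a\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
We may assume $r\ge2$. Fix $\nu\in\Sigma$ and $\epsilon$. We verify the hypothesis of Lemma \ref{reduction}.

\subsubsection{Choice of the characters.}
For a character $\eta$ of $F_v^\times$ with $\eta^2=1$, put
\[
e_v(\eta)=\varepsilon(\tfrac12,\pi_v\otimes\eta)\,\varepsilon(\tfrac12,\pi_v)\,\eta(-1).
\]
This sign is $1$ if $\pi_v$ is a principal series, and it is $\eta(-1)$ if $v$ is real. It takes both values whenever $\pi_v$ is square-integrable (\cite{Wal91}). Let $S_0$ be the set of places, real ones included, where $\pi$ is square-integrable.

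Choose signs $(s_v)_{v\in S_0}$ with $\prod_vs_v=\varepsilon(\frac12,\pi)$ and $s_\mu=\epsilon_\mu$ for $\mu\in\Sigma\smallsetminus\{\nu\}$. Changing $\epsilon_\nu$ inverts both sides of the identity we want, so we may assume that $s_\nu=\epsilon_\nu$ as well. By \eqref{SC}, $\pi$ transfers to a quaternion algebra $C$ whose only split real place is $\nu$. We look for characters satisfying, for $v\in S_0$,
\[
\begin{aligned}
e_v(\eta_1)&=s_v, & e_v(\eta_2)&=s_v\inv_vB,\\
e_v(\eta_3)&=s_v\inv_vC,\qquad & e_v(\eta_4)&=s_v\inv_vB\inv_vC,
\end{aligned}
\]
where $\inv_v\in\{\pm1\}$ is the Hasse invariant. Each of these four sets of local conditions forces the global root number of $\pi\otimes\eta_i$ to be $+1$. By \cite[Theorem B]{FH95}, each is then met by infinitely many quadratic characters with $L(\frac12,\pi\otimes\eta_i)\ne0$. We choose four such characters that are linearly independent.

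At every place we have
\[
e_v(\eta_1)e_v(\eta_2)=e_v(\eta_3)e_v(\eta_4)=\inv_vB.
\]
Hence $K_{12}$ and $K_{34}$ embed in $B$, and $B$ is the algebra selected by the criterion of Tunnell and Saito (\cite{Tun83}, \cite{Sai93}). By Waldspurger's theorem (\cite{Wal85}), both $P$ and $\wt P$ are non-zero on $\pi^B$.

The fields $K_{12}$, $K_{34}$ are real exactly at $\Sigma$, while $K_{13}$, $K_{24}$ are real exactly at $\nu$. All four characters have sign $\epsilon_\nu$ at $\nu$, and $\tilde\epsilon_\mu=-\epsilon_\mu$ for $\mu\in\Sigma\smallsetminus\{\nu\}$. Therefore $\Omega^\epsilon/\Omega^{-\tilde\epsilon}$ represents $\tau_\nu(\pi,B,\epsilon)$.

\subsubsection{Choice of the test functions.}
Take a factorizable $\Q$-valued $\Phi_f$ with $a=a(\Phi_f)\ne0$. At each real place take $\Phi_v$ supported in $\{0<x<1\}$ with $j_v(\Phi_v)\neq0$, which is possible by Lemma \ref{arch}. Let $S_1$ be a finite set outside which all places are good for $B$ and $\Phi_v$ is the unit of the spherical Hecke algebra.

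Let $h$ be a spherical Hecke operator away from $S_1$, and suppose that $\xi$ contributes to \eqref{RTF} for $\Phi*h$. We describe the algebra $D'_\xi$ locally.
\begin{itemize}
\item[$\bullet$] It is split outside $S_1$, by Proposition \ref{transfer}(b).
\item[$\bullet$] It is split at $\nu$, where $K_{13}$ is real.
\item[$\bullet$] It is ramified at the other real places. Indeed, in the primed presentation of Lemma \ref{orbits} we have $d_1,d_2<0$ there, and $0<x<1$ means $t^2<d_1d_2$.
\end{itemize}
Let $\mathcal B$ be the finite set of algebras $D'_\xi$ that arise in this way. They are division algebras because $r\geq 2$. For each $B'\in\mathcal B$ fix embeddings of $K_{13}$ and $K_{24}$, and constants $\delta_v$ as in Lemma \ref{signs}. Let $S\supset S_1$ be a finite set outside which every place is good for every $B'\in\mathcal B$ and has $\delta_v=1$.

For each $B'\in\mathcal B$ we define a function $\Phi'=\otimes_v\Phi'_v$. For $v\notin S$ we take the unit. For finite $v\in S$ we take a transfer with values in $\delta_v\Q$. For real $v$, the ratio $\psi_v(\gamma_x)/\psi_v'(\gamma'_x)=\pm\delta_v$ is constant in $x$ by continuity. The tori act freely and properly on $\{0<x<1\}$, so there is $\Phi'_v$ supported in this set with
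\[
I'(\gamma'_x,\Phi'_v)=\pm\delta_v\,I(\gamma_x,\Phi_v).
\]
It is a transfer of $\Phi_v$. Lemma \ref{arch} applies to both algebras, in its second case at $\nu$ and in its first case elsewhere. It gives
\begin{equation}\label{jj}
j'_v(\Phi'_v)\in\Q^\times\,\delta_v\,j_v(\Phi_v)\qquad\forall\ v\mid\infty .
\end{equation}

\subsubsection{Comparison.}
Each $\xi\in\Xi(F)$ is a primed invariant of exactly one algebra. So, for every spherical $h$ away from $S$, the geometric side of \eqref{RTF} for $\Phi*h$ is the sum over $B'\in\mathcal B$ of the geometric sides for $\Phi'*h$. On the spectral sides, $h$ multiplies the term of $\varrho$ by the value of its Satake transform at $\varrho$. By absolute convergence, the Stone--Weierstrass theorem and strong multiplicity one,
\[
J_{\pi^\sigma}(\Phi)=\sum_{B'\in\mathcal B}J'_{\pi^\sigma}(\Phi')\qquad\forall\ \sigma\colon L\to\R,
\]
where a term is zero if $\pi$ does not transfer to $B'$.

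Now apply Proposition \ref{spectral} to every term and divide by $\prod_{v\mid\infty}j_v(\Phi_v)$. By \eqref{jj} and $\prod_v\delta_v=1$, we obtain an identity in $L\otimes\C$,
\[
a\cdot\frac{\Omega^\epsilon}{\Omega^{-\tilde\epsilon}}=\sum_{B'}a_{B'}\cdot\frac{\Omega_{B'}^{\epsilon_\nu}}{\Omega_{B'}^{-\epsilon_\nu}},\qquad a_{B'}\in L,
\]
where $\Omega_{B'}^\pm$ are the periods of $H(\pi,B')$. By \eqref{indep}, every quotient on the right represents $\tau_\nu(A_\pi,\epsilon_\nu)$. Since $a\ne0$, we conclude that $\tau_\nu(\pi,B,\epsilon)=\tau_\nu(A_\pi,\epsilon_\nu)$. \qed

\begin{corollary}\label{jac}
Suppose that $[F:\Q]$ is odd or $\mathfrak d\ne1$. Put $m_\pi=\dim_L\Pi^U$, and consider the abelian variety $\mrm J=\prod_\pi A_\pi^{\,2^{r-1}m_\pi}$ over $F$. For every $\nu\in\Sigma$, the $\nu$-th plectic Jacobian of $X_U$ is isogenous to $\mrm J\otimes_{F,\nu}\C$.
\end{corollary}
\begin{proof}
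The plectic Jacobian is the complex torus attached to a lattice in \eqref{cusp}, endowed with its $\nu$-th Hodge structure of weight one. Every $\pi$ that occurs satisfies \eqref{SC}. By Theorem \ref{C}, this Hodge structure is $\bigoplus_\pi\mrm H^1(A_{\pi,\nu},\Q)^{2^{r-1}m_\pi}$.
\end{proof}

\section{Mumford--Tate groups}

Fix an isomorphism $\overline\Q_\ell\cong\C$. For a newform $\pi$ that transfers to $B$, let $H_\pi$ be the multiplicity space of $\pi_f^B$ in cohomology with $\overline\Q_\ell$-coefficients. Let $V_{\pi,j}$ be the two-dimensional Galois representation of $\pi$, viewed as a representation of $\mrm{Gal}(\overline\Q/\nu_j(F))$. We write $\sim$ for isomorphism after restriction to an open subgroup. By work of Langlands and Reimann (\cite{Rei97}), together with Nekov\'a\v{r}'s semisimplicity theorem (\cite{Nek18}),
\begin{equation}\label{galois}
H_\pi\sim V_{\pi,1}\otimes\cdots\otimes V_{\pi,r}.
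\end{equation}

If $\pi$ has no complex multiplication, then $V_{\pi,j}$ has monodromy group $\mrm{GL}_2$. All the $V_{\pi,j}$ have cyclotomic determinant. So Goursat's lemma yields the following fact for any finite family of such representations.
\begin{itemize}
\item[($*$)] The derived group of the connected monodromy group of the family is a product of copies of $\mrm{SL}_2$, one for each $\sim$-class.
\end{itemize}

\subsection{Proof of Theorem \ref{B}}
For a single QSV, form the motive
\[
\bigoplus_\pi\Big(h^1(A_{\pi,\nu_1})\otimes_L\cdots\otimes_Lh^1(A_{\pi,\nu_r})\Big)^{m_\pi}
\]
and add Tate motives corresponding to the Chern classes. For a product $X$, let $\mathfrak M$ be the tensor product of the motives attached to the factors. By Theorem \ref{C}, the graded Hodge structures of $X$ and $\mathfrak M$ are isomorphic. By \eqref{galois}, their graded $\ell$-adic representations are isomorphic on an open subgroup, first over $\overline\Q_\ell$ and hence over $\Q_\ell$. It therefore suffices to know the Mumford--Tate conjecture for the product of the $A_{\pi,\nu}$.

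Consider first the product of the factors without complex multiplication. By ($*$) and Faltings' theorem, its monodromy group is the whole group of symplectic similitudes commuting with the endomorphisms. That group contains the Mumford--Tate group, which contains the monodromy group by \cite{Del82}. So the three groups are equal. For the factors with complex multiplication the conjecture is classical (\cite{Poh68}), and it is stable under products of abelian varieties (\cite{Com19}).

This gives the conjugacy and the equality of dimensions. The algebraic classes span spaces of the same dimension in Betti and in $\ell$-adic cohomology, whence the last assertion. \qed

\subsection{Coincidences between newforms}
From now on $X=X_B(\mathfrak n)$ and $\mathfrak d\ne1$. Let $\mathcal P$ be the set of newforms occurring in the cohomology of $X$. They are special at the primes dividing $\mathfrak d$, so none of them has complex multiplication.

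\begin{definition}
Two elements $\pi,\pi'\in\mathcal P$ are \emph{related} if $\pi'$ is a twist of $\pi$ by a character of order at most two. When condition (ii) holds for an automorphism $\tau$, we also allow $\pi'$ to be such a twist of $\pi\circ\tau$.
\end{definition}

\begin{lemma}\label{related}
If $\pi$ and $\pi'$ are related, some linear combination of algebraic self-correspondences of $X$ induces an isomorphism $H_\pi\cong H_{\pi'}$.
\end{lemma}
\begin{proof}
For a quadratic character $\eta$, the function $\eta\circ\Nrd$ is locally constant on $X_U$ for small $U$. Multiplication by it is an algebraic correspondence identifying $H_\pi$ with $H_{\pi\otimes\eta}$. Under (ii), the ramification set of $B$ is stable under $\tau$, so $\tau$ lifts to a ring automorphism of $B$. It induces an algebraic automorphism of the tower $\{X_U\}$, which identifies $H_\pi$ with $H_{\pi\circ\tau}$. Since $\pi^B_f$ and $\pi_f'^B$ are irreducible, Hecke correspondences bring these maps back to the level of $X$.
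\end{proof}

\begin{lemma}\label{coincide}
Suppose that $V_{\pi,i}\sim V_{\pi',j}$ with $\pi,\pi'\in\mathcal P$. Under the hypotheses of Theorem \ref{A}, the forms $\pi$ and $\pi'$ are related. If {\rm(iii)} holds, then for any $r$ we have $i=j$, and $\pi'$ is a twist of $\pi$ by a character of order at most two.
\end{lemma}
\begin{proof}
If $i=j$, the two representations are irreducible on open subgroups, so they differ by a character of finite order. Its square is trivial because the determinants agree. Assume from now on that $i=1$ and $j=2$.

Suppose (i) holds. The group $\mrm{Gal}(\overline\Q/\Q)$ acts by conjugation on $\sim$-classes. The stabilizer of the class of $V_{\pi,1}$ contains the absolute Galois groups of both $\nu_1(F)$ and $\nu_2(F)$, hence that of their intersection $F_0$. Choose $g$ with $g\nu_1=\nu_2$. Condition (i) says that $g$ fixes $F_0$. So $V_{\pi,2}\sim{}^gV_{\pi,1}\sim V_{\pi,1}\sim V_{\pi',2}$, and we are back in the case $i=j$.

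Suppose (ii) holds. Then $V_{\pi\circ\tau,2}\cong V_{\pi,1}\sim V_{\pi',2}$, and we conclude in the same way.

Suppose (iii) holds. The relation $\sim$ can be read off from Frobenius traces, so it is independent of $\ell$, and we may take $\ell\ne q$. Fix an embedding $\iota\colon\overline\Q\to\overline\Q_q$ such that $\iota\nu_1$ induces $\mathfrak q$. By local-global compatibility (\cite{Car86}), the corresponding inertia group has infinite image on $V_{\pi,1}$, hence on $V_{\pi',2}$. As $\pi'$ is unramified at the other primes above $q$, the embedding $\iota\nu_2$ induces $\mathfrak q$ too. Since $F_{\mathfrak q}=\Q_q$, this forces $\nu_1=\nu_2$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Put $W=\mrm H^2(X(\C),\Q(1))$. Let $\mathcal M$ be its Mumford--Tate group and $\mathcal G$ its connected $\ell$-adic monodromy group. Let $\mathcal A$ be the identity component of the group of isometries of $W$ that fix all divisor classes and commute with all algebraic self-correspondences. We view the three groups over $\overline\Q_\ell$, by means of the comparison isomorphism. Both $\mathcal M$ and $\mathcal G$ lie in $\mathcal A$, and they have the same dimension by the proof of Theorem \ref{B}. We claim that
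\begin{equation}\label{dim}
\dim\mathcal A\le\dim\mathcal G .
\end{equation}

Let $N$ be the number of $\sim$-classes among the $V_{\pi,j}$ with $\pi\in\mathcal P$ and $j=1,2$. By \eqref{galois} and ($*$), the group $\mathcal G$ is semisimple of dimension $3N$. Choose a set $\mathcal P_0\subset\mathcal P$ of representatives for the classes of related forms. Put $n_\pi=1$ if $V_{\pi,1}\sim V_{\pi,2}$, and $n_\pi=2$ otherwise. By Lemma \ref{coincide},
\[
N\ge\sum_{\pi\in\mathcal P_0}n_\pi .
\]

The group $\mathcal A$ acts trivially on the non-cuspidal part of $W$, and it commutes with the Hecke algebra. So it acts through the four-dimensional orthogonal spaces $H_\pi$. By Lemma \ref{related}, it embeds in $\prod_{\pi\in\mathcal P_0}\mrm{SO}(H_\pi)$. Its image in the factor of $\pi$ has dimension at most $6$.

If $n_\pi=1$, then $H_\pi(1)$ contains a non-zero Tate class. By Theorem \ref{B} and the Lefschetz $(1,1)$-theorem, the Tate classes of $X$ are spanned by divisors. So $\mathcal A$ fixes a non-zero vector of $H_\pi$, and its image in $\mrm{SO}(H_\pi)$ has dimension at most $3$. In all cases the image has dimension at most $3n_\pi$, which proves \eqref{dim}.

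As $\mathcal A$ is connected, we get $\mathcal M=\mathcal A=\mathcal G$. These groups are semisimple, so the two groups attached to $W\oplus\Q(1)$ both equal $\mathcal A\times\mathbb G_m$. The cohomology of $X$ outside degree two is spanned by algebraic classes. Hence $\mrm{MT}(X)_{\Q_\ell}=G_\ell(X)$. \qed

\begin{remark}
It follows that, on every power of $X$, the Tate classes are exactly the $\Q_\ell$-linear combinations of Hodge classes. In particular, every Hodge class on a power of $X$ is fixed by an open subgroup of the Galois group in each $\ell$-adic realization.
\end{remark}

\begin{corollary}\label{cubes}
Let $r\ge1$ be arbitrary and assume {\rm(iii)}. Then the Hodge and Tate conjectures hold in all codimensions for $X$, $X^2$ and $X^3$.
\end{corollary}
\begin{proof}
By Lemma \ref{coincide} and ($*$), there is a monodromy element acting as $-1$ on every $V_{\pi,1}$ and trivially on the $V_{\pi,j}$ with $j\neq1$. It acts as $-1$ on the cuspidal part of the cohomology, and trivially on the Chern classes and on $\Q_\ell(1)$. So a Tate class on $X^n$, $n\le3$, only involves K\"unneth components with zero or two cuspidal factors. Those with none are algebraic.

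For those with two, we must show that the endomorphisms of the cuspidal part commuting with an open subgroup of the Galois group are algebraic. The projector onto the cuspidal part is a Hecke operator. Again by Lemma \ref{coincide} and ($*$), each $H_\pi$ is irreducible on open subgroups, and $H_\pi\sim H_{\pi'}$ only if $\pi'$ is a twist of $\pi$ by a character of order at most two. The endomorphisms in question are therefore generated by Hecke operators and the twisting correspondences of Lemma \ref{related}. This proves the Tate conjecture, and the Hodge conjecture follows from Theorem \ref{B}.
\end{proof}

\end{document}
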